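\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\Lip}{\mathrm{Lip}_0}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Lipschitz-free spaces in their biduals]{Projections and retractions onto Lipschitz-free spaces from their biduals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

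\begin{abstract}
We prove that the Lipschitz-free space $\F(X)$ over a Banach space $X$ is complemented in its bidual if, and only if, $X$ is isomorphic to a Hilbert space. The least norm of a projection is exactly the supremum of the relative projection constants of the finite-dimensional subspaces of $X$. In particular, $\F(\ell_2)$ is $1$-complemented in its bidual and $\F(\ell_1)$ is not complemented in its bidual, which settles two well-known questions. Next, we construct a countable uniformly discrete metric space $M$ such that $\F(M)$ is not a Lipschitz retract, nor even a uniform retract, of its bidual. So the separable case of Lindenstrauss' retraction problem has a negative answer, even among spaces with the Radon--Nikod\'ym property. Finally, we exhibit a subspace of $\ell_1$ which is a Lipschitz retract of $\ell_1$ and is not complemented in its bidual.
\end{abstract}

\maketitle

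\section{Introduction}

This paper is concerned with how far a Lipschitz-free space can be from a dual space. We first recall the objects involved. All Banach spaces are real. If $M$ is a metric space with a base point $0$, then $\Lip(M)$ is the Banach space of real Lipschitz functions on $M$ vanishing at $0$, normed by the best Lipschitz constant $\|f\|_L$. The closed linear span in $\Lip(M)^*$ of the evaluation functionals $\delta(x)$, $x\in M$, is the \emph{Lipschitz-free space} $\F(M)$. Its dual is $\Lip(M)$. We refer to \cite{survey,gk,weaver} for the general theory.

Duality of $\F(M)$ is a recurrent theme in the study of \emph{strongly norm attaining} Lipschitz maps, those which attain their Lipschitz constant at a pair of points. These maps are dense, for every range space, when $\F(M)$ has the Radon--Nikod\'ym property (RNP) \cite[Proposition 7.4]{gppr}. Godefroy asked whether, for compact $M$, their density forces $\F(M)$ to be the dual of the little Lipschitz space \cite[p.~115]{survey}. Chiclana, Garc\'ia-Lirola, Mart\'in and Rueda Zoca \cite{cgmr} gave counterexamples, whose free spaces contain $L_1$ and so are not even isomorphic to dual spaces. However, $L_1$ keeps the feature of dual spaces which matters most in the nonlinear theory: it is complemented in its bidual. This is what permits the linearisation of Lipschitz maps by weak-star limits and invariant means \cite[Chapter 7]{bl}. A weaker substitute is to be a Lipschitz retract of the bidual. The main known results on these properties are the following.
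\begin{enumerate}
\item[(P1)] If $M$ is compact and purely $1$-unrectifiable, then $\F(M)$ is a dual space \cite{agpp}.
\item[(P2)] If $\dim X=n<\infty$, there is a projection from $\F(X)^{**}$ onto $\F(X)$ whose norm is at most the Banach--Mazur distance from $X$ to $\ell_2^n$. This is due to C\'uth, Kalenda and Kaplick\'y \cite{ckk}.
\item[(N1)] A separable Banach space $X$ is isometric to a $1$-complemented subspace of $\F(X)$ \cite{gk}. Hence $\F(X)$ is not complemented in its bidual if $X$ is not, as happens for $X=c_0$.
\item[(N2)] If $\dim X\geq2$, then $\F(X)$ is not an $L$-summand of its bidual \cite{bglmps}.
\item[(N3)] There is a \emph{non-separable} Banach space which is not a uniform retract of its bidual. This is due to Kalton \cite{kalton11}.
\end{enumerate}
They leave the following questions.
\begin{enumerate}
\item[(Q1)] Is $\F(\ell_1)$ complemented in its bidual?
\item[(Q2)] Is $\F(\ell_2)$ complemented in its bidual? In general, which $\F(X)$ are, and with which constant?
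\item[(Q3)] Is every separable Banach space a Lipschitz retract of its bidual?
\item[(Q4)] Is $\F(M)$ a Lipschitz retract of its bidual at least when it has the RNP?
\end{enumerate}
Question (Q1) has received much attention because a positive answer would imply that every Banach space Lipschitz isomorphic to $\ell_1$ is linearly isomorphic to $\ell_1$; see \cite{ckk,glz}. Both (Q1) and the first part of (Q2) are recorded as open in the recent preprint \cite{bglmps}. Question (Q3) goes back to Lindenstrauss \cite{lind-nonlinear}; see also \cite{bl,glz}. It is the case left open in \cite{kalton11}, and we know of no later solution.

We answer all four questions. Theorem~\ref{theo:main} states that $\F(X)$ is complemented in its bidual exactly when $X$ is isomorphic to a Hilbert space, and it gives the best constant for every $X$. So the answer to (Q1) is negative and the answer for $\ell_2$ is positive. The reason is that a projection from $\F(X)^{**}$ has to discard, at the points of a subspace $E\subset X$, the derivatives transversal to $E$. This can only be done by projecting $X$ onto $E$.

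In Theorem~\ref{theo:example} we answer (Q3) and (Q4) in the negative with a single countable uniformly discrete metric space $M$. Its free space has the RNP, so strongly norm attaining maps on $M$ are dense for every range space. Still, $\F(M)$ is not a uniform retract of its bidual.

Finally, in Section~\ref{sect:byproduct} we show that Lindenstrauss' subspace of $\ell_1$ is a Lipschitz retract of $\ell_1$. This gives a second solution of (Q1). We do not decide whether $\ell_1$ is determined by its Lipschitz structure.

\subsection{Notation and background}
We write $B_X$ for the closed unit ball of a Banach space $X$, which is always assumed to be non-zero and has base point $0$. The derivative of $f$ is $Df$, and $\U$ is a fixed free ultrafilter on $\N$. We put
\[
p(X):=\sup_E\ \inf\{\|\pi\|\colon \pi\text{ is a projection from $X$ onto }E\},
\]
where $E$ runs over the non-zero finite-dimensional subspaces of $X$. We will use two classical theorems.
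\begin{itemize}
\item $p(X)<\infty$ if, and only if, $X$ is isomorphic to a Hilbert space (Lindenstrauss and Tzafriri \cite{lt}).
\item $p(X)=1$ if, and only if, $X$ is a Hilbert space or $\dim X\leq2$ (Kakutani \cite{kakutani}).
\end{itemize}

The following facts can be found in \cite{weaver}. On bounded subsets of $\Lip(M)$, the weak-star topology is that of pointwise convergence. A Lipschitz map from $M$ into a Banach space which vanishes at $0$ extends to an operator on $\F(M)$. Real Lipschitz functions extend from subsets with the same constant (McShane's theorem), so $\F(A)$ is a subspace of $\F(M)$ whenever $0\in A\subset M$. The \emph{metric sum} of a family of pointed metric spaces is obtained by identifying their base points and setting $d(x,y)=d(x,0)+d(0,y)$ for points in different spaces. Its free space is the $\ell_1$-sum of the corresponding free spaces.

Given $a,\eps>0$, we define a cut-off function on $X$ by $\chi_{a,\eps}(0)=1$ and
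\[
\chi_{a,\eps}(x):=\min\bigl\{1,\ \bigl(1-\eps\log(\|x\|/a)\bigr)^+\bigr\}\qquad(x\neq0).
\]
It equals $1$ if $\|x\|\leq a$ and $0$ if $\|x\|\geq ae^{1/\eps}$. Its pointwise Lipschitz constant at $x\neq0$ is at most $\eps/\|x\|$. The Lipschitz constant of a function on $X$ is the supremum of its pointwise Lipschitz constants, and $|f(x)|\leq\|f\|_L\|x\|$ for $f\in\Lip(X)$. Hence
\begin{equation}\label{eq:cutoff}
\|\chi_{a,\eps}f\|_L\leq(1+\eps)\|f\|_L\qquad(f\in\Lip(X)).
\end{equation}

\section{Linear projections from the bidual}\label{sect:linear}

Here is the main result of the paper.

\begin{theorem}\label{theo:main}
For a Banach space $X$, the following assertions are equivalent:
\begin{enumerate}
\item[(i)] $\F(X)$ is complemented in $\F(X)^{**}$.
\item[(ii)] $X$ is isomorphic to a Hilbert space.
\end{enumerate}
In this case, the least norm of a projection from $\F(X)^{**}$ onto $\F(X)$ is exactly $p(X)$.
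\end{theorem}

We record its main consequences before turning to the proof.

\begin{corollary}\label{coro:main}
\begin{enumerate}
\item[(a)] If $1\leq q\leq\infty$ and $q\neq2$, then $\F(\ell_q)$ is not complemented in its bidual.
\item[(b)] $\F(X)$ is $1$-complemented in its bidual if, and only if, $X$ is a Hilbert space or $\dim X\leq2$.
\item[(c)] The least norm of a projection from $\F(\ell_1^n)^{**}$ onto $\F(\ell_1^n)$ is of order $\sqrt n$.
\item[(d)] If $\F(X)$ is isomorphic to a complemented subspace of $\F(H)$ for a Hilbert space $H$, then $X$ is isomorphic to a Hilbert space.
\end{enumerate}
\end{corollary}

\begin{proof}
Assertion (a) is immediate, and (b) follows from Kakutani's theorem. Being complemented in the bidual is an isomorphic property which passes to complemented subspaces, and this gives (d). For (c), orthogonal projections show that $p(\ell_1^n)\leq\sqrt n$. By Kashin's theorem, $\ell_1^n$ has a subspace $E$ with $\dim E\geq n/2$ whose distance to a Euclidean space is at most an absolute constant $C$. If $\pi$ is a projection onto $E$, Grothendieck's theorem bounds its $2$-summing norm by $K_GC\|\pi\|$. That norm is at least $\sqrt{\dim E}$, the $2$-summing norm of the identity of $E$. See \cite{pisier} for these facts.
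\end{proof}

The proof of Theorem~\ref{theo:main} is divided into two inequalities. We begin with the lower one. Its key point is that a weak-star continuous operator hardly sees what happens very close to a subspace but outside it.

\begin{lemma}\label{lemma:local}
Let $E$ be a closed subspace of $X$, let $Z$ be a finite-dimensional normed space, and let $m$ be a probability measure. Let $T\colon\Lip(X)\to L_\infty(m;Z^*)$ be a weak-star to weak-star continuous operator. Suppose that $(f_n)$ is bounded in $\Lip(X)$, that $r_n\to0$, and that $f_n(x)=0$ whenever $x\in E$ or $\dist(x,E)\geq r_n$. Then $\int\|Tf_n\|\,dm\to0$.
\end{lemma}

\begin{proof}
Otherwise, we may assume that $\|f_n\|_L\leq1$ and $\int\|Tf_n\|\,dm>\eta>0$ for every $n$. For $s>0$, put
\[
f_n^s:=\operatorname{sign}(f_n)\,(|f_n|-s)^+ .
\]
This function is $1$-Lipschitz and vanishes wherever $f_n$ does. It also vanishes where $\dist(\cdot,E)\leq s$, because $|f_n|\leq\dist(\cdot,E)$. As $s\to0$, it converges weak-star to $f_n$. The norm of $L_1(m;Z^*)$ is weak-star lower semicontinuous on $L_\infty(m;Z^*)$. So there is $s_n>0$ such that $g_n:=f_n^{s_n}$ satisfies $\int\|Tg_n\|\,dm>\eta$.

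We have $\{g_n\neq0\}\subset\{s_n<\dist(\cdot,E)<r_n\}$. After passing to a subsequence, these sets are pairwise disjoint. Then $\|\sum_{n\leq N}\pm g_n\|_L\leq2$ for every $N$ and all choices of signs. Consequently, for each $z\in Z$,
\[
\sum_n|\langle Tg_n,z\rangle|\leq2\|T\|\,\|z\|\qquad m\text{-almost everywhere}.
\]
Letting $z$ run over a basis of $Z$ and integrating, we get $\sum_n\int\|Tg_n\|\,dm<\infty$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:lower}
If $P$ is a projection from $\F(X)^{**}$ onto $\F(X)$, then $p(X)\leq\|P\|$.
\end{proposition}

\begin{proof}
Let $\{0\}\neq E\subset Z$ be finite-dimensional subspaces of $X$ and let $\eps>0$. It suffices to find a projection from $Z$ onto $E$ of norm at most $(1+\eps)\|P\|$. Indeed, bounded subsets of $E$ are relatively compact. So these projections have a pointwise cluster point as $Z$ increases and $\eps\to0$, and it is a projection from $X$ onto $E$ of norm at most $\|P\|$.

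\emph{Step 1: a weak-star continuous extension of the derivative.} Identify the vector space $E$ with $\R^d$, and let $m$ be Lebesgue measure on $Q:=[-\frac12,\frac12]^d\subset E$. For $f\in\Lip(X)$, let $f^{(n)}$ be the convolution, on $Z$, of $f|_Z$ with a fixed smooth probability density supported in $\frac1nB_Z$. Then $f^{(n)}\to f$ uniformly on $Z$ and $\|Df^{(n)}(x)\|_{Z^*}\leq\|f\|_L$. Hence the formula
\[
\langle Ju,f\rangle:=\lim_{n,\U}\int_Q\langle Df^{(n)}(x),u(x)\rangle\,dm(x)
\]
defines an operator $J\colon L_1(m;Z)\to\F(X)^{**}$ with $\|J\|\leq1$.

Suppose that $u$ is smooth, takes values in $E$, and is supported in the interior of $Q$. Integration by parts gives
\[
\langle Ju,f\rangle=-\int_Qf\,\dv u\,dm=\int_Q\langle D(f|_E),u\rangle\,dm.
\]
The middle term shows that $Ju$ is the Bochner integral $-\int_Q\dv u(x)\,\delta(x)\,dm(x)$. Thus $Ju\in\F(X)$ and $PJu=Ju$.

Let $T\colon\Lip(X)\to L_\infty(m;Z^*)$ be the adjoint of $PJ\colon L_1(m;Z)\to\F(X)$. It is weak-star to weak-star continuous, $\|T\|\leq\|P\|$, and the above shows that
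\begin{equation}\label{eq:tangent}
(Tf)(x)\big|_E=D(f|_E)(x)\qquad\text{for almost every }x\in Q.
\end{equation}

\emph{Step 2: test functions.} Choose $a>0$ so small that $\chi_{a,\eps}|_E$ is supported in the interior of $Q$, and let $B$ be the open ball of $E$ with centre $0$ and radius $a$. For $\ell\in E^*$, let $h_\ell$ be the $\Z^d$-periodic function on $E$ which equals $\chi_{a,\eps}\,\ell$ on $Q$. Put
\[
h_{\ell,n}(x):=\frac{h_\ell(nx)}n,\qquad r_n:=\frac1n\max_{x\in Q}\|x\|,\qquad A_n:=\{x\in Q\colon nx\in B+\Z^d\}.
\]
The function $h_{\ell,n}$ depends linearly on $\ell$. By \eqref{eq:cutoff}, its Lipschitz constant is at most $L_\ell:=(1+\eps)\|\ell\|$. Moreover, $|h_{\ell,n}|\leq r_nL_\ell$, we have $Dh_{\ell,n}=\ell$ on $A_n$, and $m(A_n)=m(B)>0$.

Extend $h_{\ell,n}$ to an $L_\ell$-Lipschitz function on $X$, and truncate the extension between the two functions $\pm L_\ell\,(r_n-\dist(\cdot,E))^+$. We obtain $f_{\ell,n}\in\Lip(X)$ such that
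\[
f_{\ell,n}|_E=h_{\ell,n},\qquad\|f_{\ell,n}\|_L\leq L_\ell,\qquad f_{\ell,n}(x)=0\ \text{ if }\dist(x,E)\geq r_n.
\]
These extensions need not depend linearly on $\ell$.

\emph{Step 3: the limit is linear.} Define $S\colon E^*\to Z^*$ by
\[
S\ell:=\lim_{n,\U}\frac1{m(B)}\int_{A_n}Tf_{\ell,n}\,dm .
\]
Then $\|S\ell\|\leq(1+\eps)\|P\|\,\|\ell\|$, and $(S\ell)|_E=\ell$ by \eqref{eq:tangent}. Given $\ell,\ell'\in E^*$ and $\alpha,\beta\in\R$, the sequence
\[
f_{\alpha\ell+\beta\ell',n}-\alpha f_{\ell,n}-\beta f_{\ell',n}
\]
satisfies the hypotheses of Lemma~\ref{lemma:local}. Therefore $S$ is linear. Its adjoint $S^*\colon Z\to E$ is the required projection.
\end{proof}

We now turn to the upper inequality. The plan is to represent a functional by a vector measure and to keep only the tangential part of the measure. In finite dimensions, this idea is present in \cite{ckk}. The description of elements of $\F(\R^n)$ through tangential measures is due to Bouchitt\'e, Champion and Jimenez \cite{bcj}; see also the work of Alberti and Marchese \cite{am}. In infinite dimensions, we obtain the measures from weak compactness, and we replace the tangent bundle by an abstract module.

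Until the end of the section, we assume that $p:=p(X)<\infty$. In particular, $X$ is isomorphic to a Hilbert space.

Let $\M$ be the space of $X$-valued Borel measures on $X$ of the form $V=u\,m$. Here $m$ is a finite positive Borel measure concentrated on a separable set, so it is tight, and $u\in L_1(m;X)$ is Bochner integrable. The variation of $V$ is $|V|=\|u\|\,m$, and $\M$ is a Banach space with the norm $\|V\|=|V|(X)$. A \emph{submodule} of $\M$ is a closed subspace which is stable under multiplication by bounded Borel functions.

\begin{lemma}\label{lemma:module}
Every submodule $\cN$ of $\M$ is the range of a projection $\Pi$ with $\|\Pi\|\leq p$.
\end{lemma}

\begin{proof}
Fix a finite set $G=\{V_1,\dots,V_n\}\subset\cN$ and $0<\eps<1$. Write $V_i=u_i\,m$, where $m=\sum_i|V_i|$ and the $u_i$ are Borel functions with separable range. We first choose, in a Borel way, projections $\pi(x)$ from $X$ onto $E(x):=\spn\{u_1(x),\dots,u_n(x)\}$ with $\|\pi(x)\|\leq p+\eps$.

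Split $X$ into finitely many Borel sets, on each of which a fixed subfamily $(u_i(x))_{i\in I}$ is a basis of $E(x)$. If $I=\emptyset$, put $\pi(x)=0$. If $z=(z_i)_{i\in I}$ is a linearly independent tuple, there is a projection $\sum_iz_i^*\otimes z_i$ onto its span of norm less than $p+\eps$. For $z'$ near $z$, the matrix $(z_i^*(z_j'))$ is invertible. So there is a projection onto the span of $z'$ with the same kernel. Its coefficient functionals depend continuously on $z'$, and its norm is less than $p+\eps$ in a neighbourhood of $z$. Countably many such neighbourhoods cover the values of $(u_i)_{i\in I}$. This gives $\pi(x)=\sum_ic_i(x)\otimes u_i(x)$, with Borel functions $c_i\colon X\to X^*$ of separable range.

Given $V\in\M$, let $u\,m$ be its absolutely continuous part with respect to $m$, and put $\Pi_{G,\eps}V:=(\pi u)\,m$. The map $\Pi_{G,\eps}$ is linear and fixes every element of $G$. The restriction of $\Pi_{G,\eps}V$ to the set where $\max_i|\langle c_i,u\rangle|\leq N$ is a combination of $V_1,\dots,V_n$ with bounded Borel coefficients. Letting $N\to\infty$, dominated convergence shows that $\Pi_{G,\eps}V\in\cN$. Finally,
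\[
\Pi_{G,\eps}V=g\,|V|\qquad\text{for some $g$ with }\|g(x)\|\leq p+\eps\text{ for $|V|$-almost every }x.
\]
The space $L_2(|V|;X)$ is reflexive, and $g\mapsto g\,|V|$ maps it boundedly into $\M$. Hence, for fixed $V$, all the measures $\Pi_{G,\eps}V$ lie in a weakly compact subset of $\cN$. Fix an ultrafilter refining the directed set of pairs $(G,\eps)$, with $G$ increasing and $\eps\to0$. Let $\Pi V$ be the weak limit of $\Pi_{G,\eps}V$ along it. Then $\Pi$ is linear, takes values in $\cN$, fixes $\cN$, and has norm at most $p$.
\end{proof}

Let $\C$ be the algebra of functions on $X$ of the form $\phi(x_1^*(x),\dots,x_n^*(x))$, where $x_i^*\in X^*$ and $\phi\in C^1(\R^n)$ is bounded with bounded gradient. Put $\C_0:=\C\cap\Lip(X)$, with the Lipschitz norm.

The subspace $\C_0$ is $1$-norming for $\F(X)$. To see this, let $A\ni0$ be a finite subset of $X$ and let $f\in B_{\Lip(X)}$. There is an operator $\Theta\colon X\to\ell_\infty^n$ of norm at most one which is isometric on $A$. Extend $f\circ(\Theta|_A)^{-1}$ to a bounded $1$-Lipschitz function on $\ell_\infty^n$, mollify it, compose with $\Theta$, and subtract the value at $0$. This produces elements of the unit ball of $\C_0$ which approximate $f$ on $A$. We may therefore regard $\F(X)$ isometrically as a closed subspace of $\C_0^*$.

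We define an operator $\partial\colon\M\to\C_0^*$ of norm at most one by
\[
\langle\partial(u\,m),f\rangle:=\int\langle Df(x),u(x)\rangle\,dm(x)\qquad(f\in\C_0).
\]
For $R>0$, we write $B_R:=RB_X$ and
\[
\cN_R:=\{V\in\M\colon V\text{ is concentrated on $B_R$ and }\partial V\in\F(B_R)\}.
\]
Let $\cN$ be the closure in $\M$ of the increasing union of the subspaces $\cN_R$. Clearly, $\partial(\cN)\subset\F(X)$.

\begin{lemma}\label{lemma:flat}
The space $\cN$ is a submodule of $\M$.
\end{lemma}

\begin{proof}
Let $V=u\,m\in\cN_R$ and $\psi\in\C$. For $f\in\C_0$, we have $\psi f\in\C_0$ and
\[
\langle\partial(\psi V),f\rangle=\langle\partial V,\psi f\rangle-\int_{B_R}f\,\langle D\psi,u\rangle\,dm.
\]
The map $x\mapsto\psi(x)\delta(x)$ is Lipschitz on $B_R$, so it extends to an operator $S_\psi$ on $\F(B_R)$. The identity above says that
\[
\partial(\psi V)=S_\psi(\partial V)-\int_{B_R}\langle D\psi(x),u(x)\rangle\,\delta(x)\,dm(x),
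\]
where the integral is a Bochner integral in $\F(B_R)$. Hence $\psi V\in\cN_R$, and so $\cN$ is stable under multiplication by $\C$.

Now let $V\in\cN$ and let $\theta$ be a Borel function with $|\theta|\leq1$. By tightness and Lusin's theorem, $\theta$ is continuous on compact sets of almost full $|V|$-measure. On such a set it is a uniform limit of elements of $\C$, by the Stone--Weierstrass theorem. Composing with a smooth truncation, we find $\psi_n\in\C$ with $|\psi_n|\leq2$ and $\psi_n\to\theta$ in $L_1(|V|)$. Thus $\theta V=\lim\psi_nV\in\cN$.
\end{proof}

We say that $\Phi\in\F(X)^{**}=\Lip(X)^*$ is \emph{carried by} $B_R$ if it annihilates every function which vanishes on $B_R$.

\begin{lemma}\label{lemma:represent}
If $\Phi$ is carried by $B_R$, there is $V\in\M$, concentrated on $B_R$, with $\partial V=\Phi|_{\C_0}$ and $\|V\|\leq\|\Phi\|$.
\end{lemma}

\begin{proof}
Endow $K:=B_R\times B_X$ with the weak topology, for which it is compact. For $f\in\C_0$, the function $\tilde f(x,v):=\langle Df(x),v\rangle$ is continuous on $K$. By McShane's theorem and the convexity of $B_R$,
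\[
|\Phi(f)|\leq\|\Phi\|\,\bigl\|f|_{B_R}\bigr\|_L\leq\|\Phi\|\max_K|\tilde f|.
\]
The Hahn--Banach and Riesz theorems provide a signed Radon measure $\nu$ on $K$ such that $\|\nu\|\leq\|\Phi\|$ and $\Phi(f)=\int\tilde f\,d\nu$ for all $f\in\C_0$.

The support of $\nu$ is norm separable. Indeed, take an orthonormal basis $(e_\gamma)$ for an equivalent Hilbertian norm on $X\times X$. Since $K$ is bounded, $\sum_\gamma\int\langle w,e_\gamma\rangle^2\,d|\nu|(w)<\infty$. So all but countably many of the continuous functions $\langle\cdot,e_\gamma\rangle$ vanish on the support.

On a separable subspace, the weak and the norm Borel sets coincide. We can thus define, by a Bochner integral,
\[
V(A):=\int_K\mathbf 1_A(x)\,v\,d\nu(x,v)\qquad(A\subset X\text{ Borel}).
\]
The variation of $V$ is dominated by the first marginal of $|\nu|$, and $X$ has the RNP. Hence $V\in\M$ and $\|V\|\leq\|\nu\|$. Finally, $\langle\partial V,f\rangle=\int\tilde f\,d\nu=\Phi(f)$ for every $f\in\C_0$.
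\end{proof}

\begin{proposition}\label{prop:upper}
If $p=p(X)<\infty$, there is a projection from $\F(X)^{**}$ onto $\F(X)$ of norm at most $p$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lemma:module} and \ref{lemma:flat}, there is a projection $\Pi\colon\M\to\cN$ with $\|\Pi\|\leq p$. Let $\mathcal B$ be the subspace of those $\Phi\in\F(X)^{**}$ which are carried by some ball. For $\Phi\in\mathcal B$, choose $V\in\M$ concentrated on a ball with $\partial V=\Phi|_{\C_0}$, and set
\[
P_0\Phi:=\partial\,\Pi V\in\F(X).
\]
This does not depend on the choice of $V$. Indeed, if $V'$ is another choice, then $\partial(V-V')=0$. So $V-V'\in\cN_R$ for large $R$, and $\partial\Pi(V-V')=\partial(V-V')=0$. It follows that $P_0$ is linear, and $\|P_0\|\leq p$ by Lemma~\ref{lemma:represent}. If $\mu\in\F(B_R)$, the measure given by that lemma belongs to $\cN_R$, so $P_0\mu=\mu$. We extend $P_0$ by continuity to $\overline{\mathcal B}$. The extension is the identity on $\F(X)$.

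It remains to discard the part of a functional which lives at infinity. This is known \cite[Section 3]{ap}, but we include the short argument. Put $R_1=1$, $R_{k+1}=e^{2^k}R_k$ and $\chi_k:=\chi_{R_k,2^{-k}}$, so that $0\leq\chi_k\leq\chi_{k+1}\leq1$. For $\Phi\in\F(X)^{**}$, define $\Phi_k(f):=\Phi(\chi_kf)$. Then $\Phi_k\in\mathcal B$, and $\|\Phi_k\|\leq(1+2^{-k})\|\Phi\|$ by \eqref{eq:cutoff}.

If $f_1,\dots,f_n\in B_{\Lip(X)}$, the pointwise Lipschitz constant of $\sum_k(\chi_{k+1}-\chi_k)f_k$ at $x$ is at most
\[
\sum_{k=1}^n\bigl(\chi_{k+1}(x)-\chi_k(x)+2^{-k}+2^{-k-1}\bigr)\leq3.
\]
Hence $\sum_k\|\Phi_{k+1}-\Phi_k\|\leq3\|\Phi\|$. So $W\Phi:=\lim_k\Phi_k$ exists in norm and defines an operator $W\colon\F(X)^{**}\to\overline{\mathcal B}$ with $\|W\|\leq1$. It fixes every $\delta(x)$. The required projection is $P_0W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Propositions~\ref{prop:lower} and \ref{prop:upper}, assertion (i) holds exactly when $p(X)<\infty$, and the least norm of a projection is then $p(X)$. By the theorem of Lindenstrauss and Tzafriri, $p(X)<\infty$ is equivalent to (ii).
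\end{proof}

\section{A separable space which is not a retract of its bidual}\label{sect:example}

We now pass from linear projections to nonlinear retractions, and answer (Q3) and (Q4).

\begin{theorem}\label{theo:example}
There is a countable metric space $M$, with integer distances, such that no uniformly continuous map $\rho\colon B_{\F(M)^{**}}\to\F(M)$ is the identity on $B_{\F(M)}$. In particular, the separable Banach space $\F(M)$ is not a Lipschitz retract, nor a uniform retract, of its bidual.
\end{theorem}

Some comments are in order before the proof.

\begin{remark}
\begin{enumerate}
\item[(a)] Since $M$ is uniformly discrete, $\F(M)$ has the RNP and the Schur property \cite[Proposition 4.4]{kalton04}. So strongly norm attaining Lipschitz maps on $M$ are dense for every range space \cite[Proposition 7.4]{gppr}.
\item[(b)] There is also a compact metric space with the same negative property. Let $K$ be a compact convex subset of $Y=\F(M)$ which contains $0$ and has dense linear span. By \cite[Theorem 4]{go}, $Y$ is isometric to a $1$-complemented subspace of $\F(K)$. So a uniform retraction for $\F(K)$ would give one for $Y$.
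\item[(c)] The general plan is that of Kalton's non-separable example \cite{kalton11}: we place a configuration of points of the bidual very close to the space, so that a retraction produces a map which cannot exist. Kalton's configuration comes from $\ell_\infty/c_0$. Ours comes from his interlacing graphs \cite{kalton07}, which are countable.
\end{enumerate}
\end{remark}

Let $[\N]^k$ be the set of $k$-element subsets $a=\{a_1<\dots<a_k\}$ of $\N$, with the metric
\[
d_k(a,b):=\max_n\bigl|\#(a\cap[1,n])-\#(b\cap[1,n])\bigr|\leq k.
\]
We say that $(a,b)$ is \emph{interlaced} if $a_1<b_1<a_2<\dots<a_k<b_k$, and \emph{separated} if $a_k<b_1$. In the first case $d_k(a,b)=1$, and in the second $d_k(a,b)=k$.

The next lemma is a known consequence of stability; see Raynaud \cite{raynaud} and Kalton \cite{kalton07}. We give a direct proof.

\begin{lemma}\label{lemma:stable}
Let $Z$ be the $\ell_1$-sum of a sequence of finite-dimensional spaces, and let $F\colon[\N]^k\to Z$ be bounded. Then
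\[
\inf_{(a,b)\ \mathrm{separated}}\|F(a)-F(b)\|\ \leq\sup_{(a,b)\ \mathrm{interlaced}}\|F(a)-F(b)\|.
\]
\end{lemma}

\begin{proof}
All limits are taken along $\U$, and limits in $Z$ are coordinatewise. If $(w_n)$ is bounded in $Z$ and tends to $0$, then $\lim\|w_n+v\|=\lim\|w_n\|+\|v\|$ for every $v\in Z$. This is clear when $v$ has finitely many non-zero coordinates, and it follows in general by density.

Put $F_k:=F$ and, for $i=k,\dots,1$,
\begin{align*}
F_{i-1}(a_1,\dots,a_{i-1})&:=\lim_{a_i}F_i(a_1,\dots,a_i),\\
c_i(a_1,\dots,a_{i-1})&:=\lim_{a_i}\|F_i(a_1,\dots,a_i)-F_{i-1}(a_1,\dots,a_{i-1})\|.
\end{align*}
Then, for every $z\in Z$,
\begin{equation}\label{eq:peel}
\lim_{a_i}\|F_i(a_1,\dots,a_i)-z\|=c_i(a_1,\dots,a_{i-1})+\|F_{i-1}(a_1,\dots,a_{i-1})-z\|.
\end{equation}
List the $2k$ variables $a_i,b_i$ in any order which respects the order of the $a_i$ and that of the $b_i$. Take the iterated limit of $\|F(a)-F(b)\|$, beginning with the last variable of the list. After $2k$ applications of \eqref{eq:peel}, the remaining norm is $\|F_0-F_0\|=0$. So the iterated limit equals
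\[
2\sum_{i=1}^k\lim_{a_1}\cdots\lim_{a_{i-1}}c_i(a_1,\dots,a_{i-1}),
\]
whatever the order. The order $a_1,\dots,a_k,b_1,\dots,b_k$ shows that this number is at least the infimum in the statement. The order $a_1,b_1,\dots,a_k,b_k$ shows that it is at most the supremum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:example}]
For $K,R\in\N$, put $k:=KR$ and
\[
M_{K,R}:=\{(a,j)\in[\N]^k\times\N\colon j\geq a_k\},\qquad
d\bigl((a,i),(b,j)\bigr):=d_k(a,b)+R\,\mathbf 1_{i\neq j}.
\]
The base point is $o:=(\{1,\dots,k\},k)$, and the diameter is at most $2k$. Let $M$ be the metric sum of all the spaces $M_{K,R}$. It is countable and its distances are integers. Each $\F(M_{K,R})$ is the range of a norm-one projection $\pi_{K,R}$ on $\F(M)$.

We first renorm $\F(M_{K,R})$. Call a \emph{level} the set of points of $M_{K,R}$ with a given second coordinate. Every level is finite, and $\{o\}$ is a level. Let $d'(x,y):=d(x,y)$ if $x,y$ are in the same level, and $d'(x,y):=d(x,o)+d(o,y)$ otherwise. In the latter case, $R\leq d(x,y)\leq d'(x,y)\leq4k$. Hence $d\leq d'\leq4Kd$, and the free space norm $\|\cdot\|'$ associated with $d'$ satisfies
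\begin{equation}\label{eq:renorm}
\|\mu\|\leq\|\mu\|'\leq4K\|\mu\|\qquad(\mu\in\F(M_{K,R})).
\end{equation}
Since $(M_{K,R},d')$ is a metric sum of finite spaces, $(\F(M_{K,R}),\|\cdot\|')$ is an $\ell_1$-sum of finite-dimensional spaces.

Suppose now that $\rho$ is a map as in the statement, and let $\omega$ be its modulus of uniform continuity. Fix $K$ such that $\omega(\frac1{2K})\leq\frac18$, and let $R\in\N$ be arbitrary. For $a\in[\N]^k$, define
\[
y(a):=\frac{\delta(a,a_k)}{2k}\in B_{\F(M)},\qquad
\Psi(a):=w^*\text{-}\lim_{j,\U}\frac{\delta(a,j)}{2k}\in B_{\F(M)^{**}}.
\]
The norm is weak-star lower semicontinuous, so
\[
\|\Psi(a)-\Psi(b)\|\leq\frac{d_k(a,b)}{2k},\qquad\|\Psi(a)-y(a)\|\leq\frac R{2k}=\frac1{2K}.
\]
Put $F(a):=\pi_{K,R}\,\rho(\Psi(a))\in\F(M_{K,R})$. Since $\pi_{K,R}\,\rho(y(a))=y(a)$, we have $\|F(a)-y(a)\|\leq\frac18$. In particular, $F$ is bounded.

If $(a,b)$ is separated, then $\|y(a)-y(b)\|\geq\frac12$, and so $\|F(a)-F(b)\|'\geq\frac14$. If $(a,b)$ is interlaced, then $\|F(a)-F(b)\|'\leq4K\omega(\frac1{2k})$ by \eqref{eq:renorm}. Lemma~\ref{lemma:stable} yields
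\[
\frac14\leq4K\,\omega\Bigl(\frac1{2KR}\Bigr).
\]
As $K$ is fixed, letting $R\to\infty$ gives a contradiction.
\end{proof}

\section{A by-product: Lipschitz retracts of $\ell_1$}\label{sect:byproduct}

If a Banach space $Y$ is a Lipschitz retract of $\ell_1$, then $\F(Y)$ is complemented in $\F(\ell_1)$. By (N1), $Y$ is then isomorphic to a complemented subspace of $\F(\ell_1)$. So a positive answer to (Q1) would have forced every such $Y$ to be complemented in its bidual. We close by showing that this conclusion is itself false. This gives a second negative solution of (Q1). It also shows that the Lipschitz rigidity of $\ell_1$ cannot be proved by using retractions alone.

For $j\geq0$, let $H_j\subset L_1[0,1]$ be the space of functions which are constant on the dyadic intervals of length $2^{-j}$. The $\ell_1$-sum $X$ of the spaces $H_j$ is isometric to $\ell_1$. The formula $qx:=\sum_jx_j$ defines an operator of norm one from $X$ onto $L_1[0,1]$. Its kernel $Y$ was studied by Lindenstrauss \cite{lind-subspace}, to whom the second assertion below is due.

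\begin{proposition}\label{prop:byproduct}
The subspace $Y$ is a Lipschitz retract of $X\equiv\ell_1$, but it is not complemented in its bidual.
\end{proposition}

\begin{proof}
For $x\in X$ and $j\geq0$, put $\tau_j(x):=\sum_{i>j}\|x_i\|$ and
\[
T_jx:=(0,\dots,0,x_0+\dots+x_j,x_{j+1},x_{j+2},\dots),
\]
with the sum in position $j$. Then $\|T_j\|\leq1$, $qT_j=q$, and
\begin{equation}\label{eq:tail}
\|T_jx\|\leq\|qx\|+2\tau_j(x).
\end{equation}
In particular, $x-T_jx\in Y$ for every $x$, and $T_jx\to0$ when $x\in Y$. If $P$ were a projection from $Y^{**}$ onto $Y$, then $x\mapsto P\bigl(w^*\text{-}\lim_{j,\U}(x-T_jx)\bigr)$ would be a projection from $X$ onto $Y$. Then $L_1[0,1]$ would embed into $\ell_1$, which is impossible.

To build the retraction, we average the operators $T_j$ over indices chosen according to the tail of $x$. This is in the spirit of the retractions constructed in \cite{kalton11,lind-nonlinear}. For $t\in\ell_1$ with non-negative coordinates and $s\geq0$, let
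\[
w_j(t,s):=\min\Bigl\{t_j,\ \Bigl(s-\sum_{i>j}t_i\Bigr)^+\Bigr\},\qquad\text{so that}\quad\sum_jw_j(t,s)=\min\{s,\|t\|_1\}.
\]
Increasing $s$ by $h$ decreases no $w_j$, and it increases their sum by at most $h$. Increasing one coordinate $t_i$ by $h$ increases $w_i$ by at most $h$, increases no other $w_j$, and does not decrease the sum. Changing one variable at a time and passing to the limit, we get
\begin{equation}\label{eq:weights}
\|w(t,s)-w(t',s')\|_1\leq2\|t-t'\|_1+|s-s'|.
\end{equation}

For $x\in Y$, put $\sigma(x):=0$. For $x\notin Y$, put $s:=\|qx\|$ and $t:=(\|x_j\|)_j$, and define
\[
m_j(x):=\frac{w_j(t,s)}s,\qquad\sigma(x):=\sum_jm_j(x)\,T_jx.
\]
Since $s\leq\|t\|_1$, we have $\sum_jm_j(x)=1$. So $q\sigma(x)=qx$, and $x\mapsto x-\sigma(x)$ is a retraction from $X$ onto $Y$. If $m_j(x)>0$, then $\tau_j(x)<s$, and \eqref{eq:tail} gives $\|T_jx\|\leq3s$. In particular, $\|\sigma(x)\|\leq3s$.

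It remains to check that $\sigma$ is Lipschitz. Let $x,x'\in X$ and $h:=\|x-x'\|$, and suppose that $s:=\|qx\|\geq s':=\|qx'\|$. If $s\leq2h$, then $\|\sigma(x)-\sigma(x')\|\leq3s+3s'\leq12h$. Otherwise $s'\geq s-h>0$, and \eqref{eq:weights} gives
\[
\sum_j|m_j(x)-m_j(x')|\leq\frac{3h}s+\frac{s-s'}s\leq\frac{4h}s.
\]
If $m_j(x)>0$ or $m_j(x')>0$, then $\|T_jx\|\leq3s+h\leq4s$. Therefore
\[
\|\sigma(x)-\sigma(x')\|\leq\sum_j|m_j(x)-m_j(x')|\,\|T_jx\|+\sum_jm_j(x')\,\|T_j(x-x')\|\leq17h.\qedhere
\]
\end{proof}

We do not know whether $Y$ is Lipschitz isomorphic to $\ell_1$, nor whether $\F(\ell_1)$ is a Lipschitz retract of its bidual.

\end{document}
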